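# Unitarity of unipotent Arthur packets for $p$-adic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every representation in a microlocal Arthur packet of unipotent representations of a reductive $p$-adic group is unitary. The proof is local and uniform, and places no condition on $p$. It combines the Hodge–Riemann relations with an action of $SU(2)$ on Slodowy slices that comes from Nahm's equations.

## 1. Introduction

Let $k$ be a finite extension of $\mathbb Q_p$. Let $\mathbf G$ be a connected reductive $k$-group that splits over an unramified extension. For $\mathbf G$ simple and adjoint, Lusztig [L3] classified the unipotent representations of $\mathbf G(k)$ by Langlands parameters and determined the tempered ones. Solleveld [So3] extended this to all such $\mathbf G$. Arthur [A1] conjectured that a much larger family than the tempered one is unitary.

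An unramified Arthur parameter is an $L$-homomorphism
$$\psi:W_k\times SL_2\times SL_2\to{}^L\mathbf G$$
that is unramified and bounded on $W_k$. It gives two commuting $\mathfrak{sl}_2$-triples $(e,h,f)$ and $(e',h',f')$, and an infinitesimal parameter $\lambda_\psi(w)=\psi(w,1,1)|w|^{(h+h')/2}$. Let $V$ be the subspace of the dual Lie algebra on which $\lambda_\psi(w)$ acts by $|w|$ for all $w$. The centralizer of $\lambda_\psi$ has finitely many orbits on $V$. Let $C_\psi$ be the orbit of $e$.

An irreducible unipotent representation $\pi$ with infinitesimal parameter $\lambda_\psi$ corresponds to a simple equivariant perverse sheaf $P(\pi)$ on $V$. Following [Vo, CFMMX], the microlocal Arthur packet is defined by characteristic cycles:
$$\Pi_\psi=\{\pi:\ \overline{T^*_{C_\psi}V}\text{ occurs in }CC(P(\pi))\}.$$

**Theorem A.** *For every $\mathbf G$ as above and every unramified Arthur parameter $\psi$, all members of $\Pi_\psi$ are unitary.*

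### Previous results

- For $e'=0$ the packet is tempered, by [KL, L3, So3].
- For $e=0$ it consists of Aubert duals of tempered representations (see [AO]). Their unitarity follows from the work of Barbasch–Moy [BM] and Barbasch–Ciubotaru [BC1].
- The theorem is known for $GL_n$ [CR], and the packets for $G_2$ are worked out in [CFZ].
- For classical groups Arthur [A2] constructed unitary packets by global methods. Ciubotaru–Okada [CO] identify them with $\Pi_\psi$ for split $SO_{2n+1}$ when $p\ge 6n+4$. See [C+] for further comparisons.
- For exceptional groups, [CO] computes the packets with real infinitesimal character.
- The analogue for real groups was recently completed by Adams–Ionov–Mason-Brown–Vogan [AIMV].

I know of no earlier proof for general $\psi$ in types $E_7$ and $E_8$, and of no earlier uniform proof.

Theorem A is deduced from Theorem B (§2), a statement about all of Lusztig's geometric graded Hecke algebras. The method also gives a $p$-adic analogue of the Schmid–Vilonen signature conjecture at rational central character (Theorem C, §8).

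### Method

A graded Hecke algebra has two natural anti-involutions, $\bullet$ and $*$ [BC2]. Unitarity refers to $*$, whereas Verdier duality gives $\bullet$.

We realize the members of a packet in a vanishing-cycle module. This module carries a $\bullet$-invariant form whose sign alternates along a Lefschetz decomposition. We then show that a rotation in $SU(2)$ acts by exactly these alternating signs and converts $\bullet$ into $*$.

The use of Hodge theory for unitarity comes from the theory of real groups [SV, DV]. Projectivizing a contracting cone to apply hard Lefschetz goes back to [BL]; see also [Wi, Ci]. The rotations come from Kronheimer's theorem [Kr], and the convexity argument in §4 is modelled on Donaldson's [Do].

## 2. Graded Hecke algebras

Let $G$ be a connected complex reductive group with nilpotent cone $\mathcal N\subset\mathfrak g$. The group $G\times\mathbb C^*$ acts on $\mathfrak g$ by $(g,z)x=z^{-2}\mathrm{Ad}(g)x$. Write $\mathfrak z(x)$ for the centralizer of $x$ in $\mathfrak g$. Sheaves have complex coefficients.

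Fix a parabolic subgroup $LU$, a nilpotent $L$-orbit $\mathcal C$, and an irreducible cuspidal local system $\mathcal F$ on $\mathcal C$. Let $K$ be the direct image of the intersection complex of $\mathcal F$ under the projective map
$$G\times^{LU}(\overline{\mathcal C}+\mathfrak u)\longrightarrow\mathcal N. \tag{1}$$
Put $W=N_G(L)/L$ and $\mathfrak t=\operatorname{Lie}Z(L)$. Let $\mathfrak t^*_{\mathbb R}$ be the real span of the characters of $L$.

We use two results of Lusztig [L1, L2]. For their formulation on $\mathcal N$, see [So1, Theorem 2.2] and [So2].

**(H1)** The complex $K$ is a semisimple perverse sheaf, and
$$\mathbf H:=\operatorname{Ext}^*_{G\times\mathbb C^*}(K,K)=\mathbb C[W]\otimes S(\mathfrak t^*)[r].$$
Here $W$ has degree $0$, and the central element $r$ generates $H^2_{\mathbb C^*}(\mathrm{pt},\mathbb Z)$. Characters of $L$ act by Chern classes on the source of (1). For simple roots $\alpha$,
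$$\xi s_\alpha-s_\alpha\, s_\alpha(\xi)=c_\alpha r\langle\xi,\alpha^\vee\rangle,\qquad c_\alpha\in\mathbb Z\setminus\{0\}. \tag{2}$$

Put $H=\mathbf H/(r-1)$. Let $T=\mathbb C^*$ act on $\mathfrak g$ through a cocharacter
$$\nu(z)=(\lambda(z),z^n)\in G\times\mathbb C^*,\qquad n>0, \tag{3}$$
and put $V=\mathfrak g^T\subset\mathcal N$.

**(H2)** After inverting $r$, localization identifies $K|_V$ with a complex $K_\nu=\bigoplus_P M(P)\otimes P$ on which $T$ acts trivially. Here $P$ runs over the simple $Z_G(\lambda)$-equivariant perverse sheaves on $V$, and the $M(P)$ are finite-dimensional graded spaces. Consider
$$H\to\operatorname{Ext}^*(K_\nu,K_\nu)\to\prod_P\operatorname{End}M(P),$$
where the second map kills the positive Ext groups between the $P$. This makes the nonzero $M(P)$ into the simple $H$-modules with the central character attached to $\nu$.

For $\xi\in\mathfrak t^*$ set
$$\tilde\xi=\xi-\frac r2\sum_{\alpha>0}c_\alpha\langle\xi,\alpha^\vee\rangle s_\alpha .$$
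These elements satisfy the standard relations $w\tilde\xi w^{-1}=\widetilde{w(\xi)}$ and $[\tilde\xi,\tilde\eta]\in r^2\mathbb C[W]$.

There are two conjugate-linear anti-involutions, both fixing $r$ and sending $w$ to $w^{-1}$, given by
$$\tilde\xi^{\bullet}=\tilde\xi,\qquad \tilde\xi^{*}=-\tilde\xi\qquad(\xi\in\mathfrak t^*_{\mathbb R}).$$
An $H$-module is *unitary* if it has a positive definite $*$-invariant Hermitian form.

**Theorem B.** *Let $\varphi,\varphi':SL_2\to G$ be commuting homomorphisms with triples $(e,h,f)$ and $(e',h',f')$. Take $\lambda(z)=z^{h+h'}$ and $n=1$ in (3), and let $C=Z_G(\lambda)e$. If $\overline{T^*_CV}$ occurs in $CC(P)$, then $M(P)$ is unitary or zero.*

An invariant Hermitian metric on $\mathcal F$ identifies $K$ with the complex conjugate of its Verdier dual. Taking adjoints gives a graded conjugate-linear anti-automorphism $\dagger$ of $\mathbf H$.

**Lemma 1.**

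(a) *We have $\dagger=\bullet$.*

(b) *Let $j$ be a graded automorphism of $\mathbf H$ with $j(r)=-r$. Suppose that $j$ is the identity modulo $r$ and fixes $(\mathfrak t^*)^W$. Then $j$ fixes $W$ and every $\tilde\xi$.*

*Proof.* (a) Cup product with a real class is self-adjoint, so $\dagger$ fixes $r$ and $\mathfrak t^*_{\mathbb R}$. Apply $\dagger$ to (2), and compare with (2) for $s_\alpha(\xi)$. This shows that $x=s_\alpha^\dagger-s_\alpha\in\mathbb C[W]$ satisfies $x\xi=s_\alpha(\xi)x$ for all $\xi$. Reducing modulo $r$ gives $x\in\mathbb Cs_\alpha$. Since $c_\alpha\neq0$, we get $x=0$.

(b) By degree, $j$ fixes $W$, and $j(\tilde\xi)=\tilde\xi+r\sum_w b_w(\xi)w$ for linear forms $b_w$. Conjugating by $w$ gives $b_w(w(\xi))=b_w(\xi)$. So $b_w$ vanishes on the image of $1-w$.

Now apply $j$ to $[\tilde\xi,\tilde\eta]\in r^2\mathbb C[W]$ and take the term of first order in $r$:
$$b_w(\eta)\,(\xi-w(\xi))=b_w(\xi)\,(\eta-w(\eta)).$$
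For $w\ne1$, choosing $\xi\neq0$ in the image of $1-w$ gives $b_w=0$. Finally $b_1$ is $W$-invariant and vanishes on $(\mathfrak t^*)^W$, so $b_1=0$. ∎

## 3. Hodge–Riemann relations

Call a finite-dimensional graded $\mathbf H$-module $B$ *polarizable* if it has the following two properties.

**(HL)** The map $r^d:B^{-d}\to B^d$ is bijective for all $d\geq0$. Thus $B=\bigoplus r^m\mathrm{Prim}^{-d}$ over $0\le m\le d$, where $\mathrm{Prim}^{-d}=\ker(r^{d+1}|B^{-d})$.

**(HR)** There are sesquilinear pairings $B^{2i}\times B^{-2i}\to\mathbb C$ such that $(ax,y)=(x,a^\bullet y)$ for $a\in\mathbf H$, and
$$(-1)^m(x,x)>0\quad\text{for }0\ne x\in r^m\mathrm{Prim}^{-2m}.$$

The summands $r^m\mathrm{Prim}^{-2m}$ of $B^0$ are then orthogonal, because $r^\bullet=r$. So the form on $B^0$ is Hermitian. Finite direct sums and graded direct summands of polarizable modules are polarizable.

Take any $\nu$ as in (3) and any $e\in V$. Choose a $\lambda$-homogeneous triple $(e,h,f)$. The Slodowy slice $S=e+\mathfrak z(f)$ is a linear representation of $T$ with origin $e$. It is transverse to the $G$-orbits, so $K_S=K|_S[-\dim Ge]$ is perverse.

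For $N\ge1$ let $E=S\times\mathbb C^N$, with $T$ acting on $\mathbb C^N$ by weight $-1$. Decompose $E=E^-\oplus E^{\ge0}$ by the signs of the weights. Put
$$X=(E\setminus E^{\geq0})/T,\qquad Q=\operatorname{Spec}\mathbb C[E]^T .$$
The natural map $p:X\to Q$ is projective, and $p^{-1}(0)=(E^-\setminus0)/T$. The class $r$ becomes a nonzero rational multiple of a $p$-ample class.

The torus $T$ acts properly, with finite stabilizers, on $E\setminus E^{\ge0}$. So $K_S\boxtimes\mathbb C[N-1]$ defines a perverse sheaf on the quotient stack. Let $K_X$ be its direct image on the coarse space $X$. It is perverse and conjugate self-dual, and $\mathbf H$ acts on it by Ext classes.

By the decomposition theorem,
$${}^p\mathcal H^d(p_*K_X)=\bigoplus_A B_A^d\otimes A, \tag{4}$$
where $A$ runs over simple perverse sheaves on $Q$. By functoriality, each $B_A=\bigoplus_dB_A^d$ is a graded $\mathbf H$-module.

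**Proposition 2.** *Every $B_A$ is polarizable.*

*Proof.* Pull (1) back to $E\setminus E^{\ge0}$ and divide by $T$. This exhibits $K_X$ as the projective direct image of the intersection complex of a local system with finite monodromy. Such a local system is a summand of the complexification of a rational one with finite monodromy, so Saito's theory applies. Since $K_X$ is perverse, [Sa, Théorème 5.3.1] shows that it is a pure Hodge module, polarized by its self-duality up to a constant.

The algebra $\mathbf H$ acts by morphisms of Hodge type $(i,i)$. This is clear for $r$ and for Chern classes. For $W$, take a point $x$ in a nilpotent orbit $\mathcal O$. By cleanness of $\mathcal F$ and [L1, Proposition 1.2], $\mathcal H^{-\dim\mathcal O}(K)_x$ is the group $H_c^{2d}$ of a variety of dimension at most $d$, with coefficients of finite monodromy. It therefore has type $(d,d)$. Hence every endomorphism of the perverse sheaf $K$ has type $(0,0)$, and so does the induced endomorphism of $K_X$.

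Now apply [Sa, Théorème 5.3.1] to $p$. Let $Z=\operatorname{supp}A$. Take the part of (4) with strict support $Z$, and its fibre at a general point $y\in Z$. This gives a graded $\mathbf H$-module $B_Z$ whose graded pieces are Hodge structures. Relative hard Lefschetz gives (HL).

Duality gives pairings $q:B_Z^{2i}\times B_Z^{-2i}\to\mathbb C$, which are $\bullet$-invariant by Lemma 1(a). Let $\mathsf C$ be the Weil operator. The polarization statement in Saito's theorem gives a constant $\epsilon\ne0$, independent of $m$, such that
$$\epsilon(-1)^m q(\mathsf Cx,r^{2m}x)>0\qquad(0\ne x\in\mathrm{Prim}^{-2m}).$$
By the preceding paragraph on Hodge types, $\mathsf C$ commutes with $\mathbf H$. So $\epsilon q(\mathsf C\,\cdot,\cdot)$ satisfies (HR). Finally, $B_A$ is a graded direct summand of $B_Z$. ∎

## 4. Rotating the Slodowy slice

In §§4–6 we are in the setting of Theorem B.

Choose a maximal compact subgroup $G_c$ containing $\varphi(SU(2))\varphi'(SU(2))$, with Lie algebra $\mathfrak k$. Extend an invariant inner product $\langle\ ,\ \rangle$ on $\mathfrak k$ bilinearly to $\mathfrak g$. Put
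$$Y=S\cap\mathcal N,\qquad F(x)=-\langle f',x\rangle .$$
The function $F$ is $T$-invariant, and $F(e)=0$. The *dilations* $x\mapsto c\,\mathrm{Ad}(c^{-h/2})x$, for $c>0$, commute with $T$. They multiply $F$ by $c$, and contract $S$ to $e$ as $c\to0$.

Identify the unit circle $T_c\subset T$ with the diagonal torus of $SU(2)$. Choose a basis of $\mathfrak{su}(2)$ with $[\varepsilon_1,\varepsilon_2]=\varepsilon_3$ and cyclically, such that the standard triple is $(\varepsilon_1+i\varepsilon_2,\ 2i\varepsilon_3,\ -\varepsilon_1+i\varepsilon_2)$. Put $a_l=d\varphi(\varepsilon_l)$ and $b_l=d\varphi'(\varepsilon_l)$.

**Proposition 3.**

(a) *There is a continuous action of $SU(2)$ on $\mathcal N$ that commutes with $G_c$ and preserves each $G$-orbit, in which $\operatorname{diag}(z,z^{-1})$ acts by $z^{-2}$.*

(b) *The action of $T_c$ on $Y$ extends to a continuous action of $SU(2)$. There is a continuous map $Y\to G$, $y\mapsto g_y$, with $g_{zy}=\lambda(z)g_y\lambda(z)^{-1}$ for $z\in T_c$, such that*
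$$\iota:Y\to\mathcal N,\qquad\iota(y)=\mathrm{Ad}(g_y)y,$$
*is equivariant for $\gamma\mapsto(\varphi(\gamma)\varphi'(\gamma),\gamma)\in G_c\times SU(2)$.*

(c) *There are continuous functions $m_1,m_2,m_3:Y\to\mathbb R$ with*
$$m_1+m_2=\operatorname{Re}F,\qquad m_1-m_2=\operatorname{Re}\langle e',\cdot\rangle .$$
*If $\mathrm{Ad}(\gamma)\varepsilon_l=\pm\varepsilon_{l'}$, then $m_{l'}(\gamma y)=m_l(y)$.*

(d) *The function $m_3$ is nondecreasing along the flow $R^\tau=\mathrm{Ad}\exp(\tau h'/2)$.*

*Proof.* **Step 1: Nahm's equations.** Let $\mathcal M$ be the set of solutions $\Theta:(0,\infty)\to\mathfrak k^3$ of
$$\dot\Theta_1=-[\Theta_2,\Theta_3]\quad\text{(and cyclically)}$$
such that $t\Theta(t)$ is bounded and tends to $a=(a_1,a_2,a_3)$ as $t\to0$. Topologize $\mathcal M$ by the value $\Theta(1)$.

In the variable $\log t$, the triple $A=t\Theta$ follows the gradient flow of
$$\tfrac12\sum|A_l|^2-\langle A_1,[A_2,A_3]\rangle .$$
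The critical points are the homomorphisms $\mathfrak{su}(2)\to\mathfrak k$.

A spin $s$ summand of $\mathfrak g$ under $\varphi$ contributes summands of spins $s+1$, $s$, $s-1$ to $\mathfrak g^3$, when these occur. On them the Hessian at $a$ has eigenvalues $s+1$, $0$, $-s$, respectively. Its kernel is tangent to $G_ca$. So the function is Morse–Bott, and its positive eigenvalues are at least $1$.

By the unstable manifold theorem, $\delta=\Theta-a/t$ is $O(t^{-\epsilon})$ as $t\to0$, for every $\epsilon>0$ and locally uniformly on $\mathcal M$. In particular $t^{1/4}\delta$ depends continuously on $\Theta$ in the supremum norm on $(0,1]$.

**Step 2: the normal form at the pole.** Put $\alpha=i\Theta_3$ and $\beta=\Theta_1+i\Theta_2$, so that $\dot\beta=-[\alpha,\beta]$. We claim there are a unique path $u(t)=g(t)t^{-h/2}$ in $G$ and a unique $x\in S$ with
$$\dot uu^{-1}=-\alpha,\qquad g(t)=1+O(t^{3/4})\ \ (t\to0),\qquad\beta=\mathrm{Ad}(u)x. \tag{5}$$

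Write $g=\exp\eta$. The first equation becomes $\dot\eta=-[h,\eta]/2t+\Xi(\eta)\delta_3$, with $\Xi$ smooth near $0$. On the component of $h$-weight $l$ we solve
$$\eta_l(t)=t^{-l/2}\int_{t_l}^t s^{l/2}\,(\Xi(\eta)\delta_3)_l\,ds .$$
Here $t_l=0$ for $l\ge-1$, and $t_l$ is a small positive number $t_*$ for $l\le-2$. This is a contraction on $(0,t_*]$. Its solution is $O(t^{3/4})$ and is continuous in $\Theta$.

The element $x=\mathrm{Ad}(u^{-1})\beta$ is constant, and $\mathrm{Ad}(t^{-h/2})x=e/t+O(t^{-1/4})$. So $x\in e+\mathfrak g_{\le0}$, for the grading by $h$. The action map
$$\exp(\mathfrak g_{\le-2})\times S\to e+\mathfrak g_{\le0}$$
is an isomorphism, by a standard property of Slodowy slices. The first two conditions in (5) determine $u$ exactly up to right multiplication by $\exp(\mathfrak g_{\le-2})$. This proves the claim, and shows that $x$ and $u(1)$ are continuous in $\Theta$.

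Write $\kappa(\Theta)=x$. Kronheimer proves [Kr, Theorem 1 and its proof] that this normal form is a bijection
$$\kappa:\mathcal M\to Y.$$
He also proves that the $G$-orbit of $\kappa(\Theta)$ corresponds to the conjugacy class of the homomorphism $\lim_{t\to\infty}t\Theta(t)$.

**Step 3: $\kappa$ is a homeomorphism.** On the nonpositively curved symmetric space $G_c\backslash G$, the function
$$\Phi_x(G_cg)=\tfrac14|\mathrm{Ad}(g)x|^2$$
is geodesically convex. The path $G_cu(t)$ has velocity $-\alpha$. Its acceleration is
$$-\dot\alpha=\tfrac12[\beta,\beta^*]=\operatorname{grad}\Phi_x,\qquad\text{where }\beta^*=-\Theta_1+i\Theta_2. \tag{6}$$

A nonzero nilpotent element is not normal. By compactness, $|[\beta,\beta^*]|$ is therefore bounded below by a fixed positive multiple of $|\beta|^2$. So $\phi=\frac14|\beta|^2$ satisfies $\ddot\phi\ge c\phi^2$, with $c>0$ independent of $\Theta$.

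Since $\phi\to0$ at infinity, we have $\dot\phi\le0$ and $\dot\phi^2\ge\frac23c\phi^3$. Integrating gives a uniform bound for $t^2\phi$. The three functions $|\Theta_l|^2$ have the same derivative and tend to zero, so they are equal. Hence $t\Theta(t)$ is bounded uniformly on $\mathcal M$.

It follows that $\mathcal M$ is closed in the unstable manifold of $a$. So $\mathcal M$ is a cone with compact link for the rescalings $\Theta(t)\mapsto c\Theta(ct)$. By uniqueness in (5), $\kappa$ takes these rescalings to the dilations of $Y$. The continuous bijection $\kappa$ is therefore proper, and hence a homeomorphism.

**Step 4: the actions.** View $\Theta(t)$ as a linear map $\mathfrak{su}(2)\to\mathfrak k$.

First apply the above with $\varphi$ trivial. Then $\Theta\mapsto\beta(0)$ identifies $\mathcal N$ with the solutions on $[0,\infty)$ that are $O(1/t)$ at infinity. The action $\Theta\mapsto\Theta\circ\mathrm{Ad}(\gamma^{-1})$ gives (a).

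For general $\varphi$, let $\gamma\in SU(2)$ act on $\mathcal M$ by
$$\Theta\mapsto\mathrm{Ad}(\varphi(\gamma)\varphi'(\gamma))\circ\Theta\circ\mathrm{Ad}(\gamma^{-1}).$$
This preserves the pole. By uniqueness in (5), an element $z\in T_c$ conjugates $u$ by $\lambda(z)$ and sends $x$ to $z^{-2}\mathrm{Ad}(\lambda(z))x$.

Put $g_x=u(1)$. Then $\iota(x)=\beta(1)$, so $\iota$ is the translation $\Theta\mapsto\Theta(1+\cdot)$. This proves (b).

**Step 5: the functions $m_l$.** Let $\zeta$ centralize $(e,h,f)$. Then
$$\langle\zeta,\beta(t)\rangle=t^{-1}\langle\mathrm{Ad}(g^{-1})\zeta,e\rangle+\langle\mathrm{Ad}(g^{-1})\zeta,\mathrm{Ad}(t^{-h/2})(x-e)\rangle .$$
We have $\langle\zeta,e\rangle=0$ and $\langle[\eta,\zeta],e\rangle=0$, so the first term is $O(t^{1/2})$. Therefore $\langle\zeta,\beta(t)\rangle\to\langle\zeta,x\rangle$ as $t\to0$.

Taking real and imaginary parts, and using the action of $SU(2)$, we see that the limits
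$$m_l(x)=\lim_{t\to0}\langle b_l,\Theta_l(t)\rangle=\lim_{t\to0}\langle b_l,\delta_l(t)\rangle$$
exist and are continuous. They satisfy (c), because $-f'=b_1-ib_2$ and $e'=b_1+ib_2$.

**Step 6: monotonicity.** Let $\tau>0$, $z=\exp(i\tau b_3)$ and $x^+=\mathrm{Ad}(z)x=R^\tau x$. Mark the data attached to $x^+$ with a plus sign.

The paths $G_cu(t)$ and $G_cu^+(t)z$ both solve (6) for the same convex function $\Phi_x$. In nonpositive curvature, this implies that half their squared distance, $D(t)$, is convex. Their speeds are $O(1/t)$, so $D(t)=O(\log^2t)$ at infinity. Hence $\dot D\le0$ everywhere.

Take the polar decomposition
$$u^+zu^{-1}=g^+zg^{-1}=v\exp\omega,\qquad v\in G_c,\quad\omega\in i\mathfrak k.$$
As $t\to0$ we have $v=1+O(t^{3/4})$ and $\omega=i\tau b_3+O(t^{3/4})$. Write $(\ ,\ )$ for the positive inner product on $i\mathfrak k$. The first variation formula gives
$$\dot D=(\alpha-\mathrm{Ad}(v^{-1})\alpha^+,\ \omega).$$

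The poles of $\alpha$ and $\alpha^+$ contribute $(h-\mathrm{Ad}(v^{-1})h,\omega)/2t$. This is $O(t^{1/2})$, because $[h,b_3]=0$ kills the first-order term. The remaining terms tend to $\tau(m_3(x)-m_3(x^+))$. Thus $m_3(x)\le m_3(x^+)$. ∎

## 5. A half-turn acts trivially on the Morse group

Since $SU(2)$ is simply connected, a $G_c$-equivariant local system on a nilpotent orbit is uniquely $G_c\times SU(2)$-equivariant. Deligne's construction of intersection complexes then makes $K$ an object of the $G_c\times SU(2)$-equivariant derived category of $\mathcal N$. This extends its given $G_c\times U(1)$-equivariant structure. We may compute $\mathbf H$ with the compact group $G_c\times U(1)$.

By Proposition 3(b), the map $y\mapsto g_y$ gives a $T_c$-equivariant isomorphism $K|_Y\cong\iota^*K$ that commutes with $\mathbf H$. In this way $K_S$, regarded as a complex on $Y$, becomes $SU(2)$-equivariant.

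Let $j_3=\operatorname{diag}(i,-i)\in T_c$. Choose $\gamma\in SU(2)$ acting by $\varepsilon_1\mapsto\varepsilon_2\mapsto\varepsilon_3\mapsto\varepsilon_1$, and put
$$j=\gamma j_3\gamma^{-1}.$$
This is a half-turn about $\varepsilon_1$. It inverts $T_c$ and fixes each $m_l$. So it preserves
$$\Omega=\{y\in Y:\operatorname{Re}F(y)>0\}=\{m_1+m_2>0\}.$$

The element $j$ induces a graded automorphism of $\mathbf H$ with $j(r)=-r$. The factor $\varphi(j)\varphi'(j)\in G_c$ has no effect here, since inner automorphisms act trivially on equivariant Ext groups.

By the Gysin sequence, $\mathbf H/r\mathbf H$ embeds in $\operatorname{Ext}^*_{G_c}(K,K)$. The connected group $SU(2)$ acts trivially on the latter. Also $j$ fixes $(\mathfrak t^*)^W$, which comes from $H^2_G(\mathrm{pt})$. Lemma 1(b) therefore gives
$$j(w)=w,\qquad j(\tilde\xi)=\tilde\xi,\qquad j(r)=-r. \tag{7}$$

**Proposition 4.** *The element $j$ acts as the identity on $H^*(Y,\Omega;K_S)$.*

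*Proof.* We use the following homotopy principle. Suppose $K_S$ is equivariant for a flow on $Y$. Let $O'\subset O$ be open sets that are stable in forward time, and suppose that every point of $O$ eventually enters $O'$. Then restriction $H^*(O,K_S)\to H^*(O',K_S)$ is an isomorphism.

To see this, let $O_n$ be the set of points of $O$ that lie in $O'$ at time $n$. The flow makes $O'\subset O_n$ a homotopy equivalence compatible with $K_S$, and $O$ is the increasing union of the $O_n$.

Now consider
$$\Omega\ \supset\ \Omega'=\{m_1>0,\ m_2>0,\ m_2+m_3>0\}\ \supset\ \Omega''=\{m_1,m_2,m_3>0\}.$$
By Proposition 3(c),(d), along $R^\tau$ the function $m_3$ is nondecreasing, and
$$m_1(\tau)=m_1\cosh\tau+m_2\sinh\tau,\qquad m_2(\tau)=m_2\cosh\tau+m_1\sinh\tau .$$
So the principle applies to $\Omega'\subset\Omega$.

The complex $K_S$ is also equivariant for the flow $\gamma R^\tau\gamma^{-1}$. Along this flow $m_1$ is nondecreasing, and
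$$m_2(\tau)=m_2e^{-\tau}+(m_2+m_3)\sinh\tau,\qquad m_3(\tau)=m_3e^{-\tau}+(m_2+m_3)\sinh\tau .$$
So the principle applies to $\Omega''\subset\Omega'$.

Restriction therefore gives an isomorphism
$$H^*(Y,\Omega;K_S)\xrightarrow{\ \sim\ }H^*(Y,\Omega'';K_S)$$
that commutes with $j$ and $j_3$. The element $j_3$ acts trivially on the left side, because the connected group $T_c$ preserves $\Omega$. Hence it acts trivially on the right side. But $\gamma$ preserves $\Omega''$, so $j=\gamma j_3\gamma^{-1}$ also acts trivially there. ∎

Define the finitely generated graded $\mathbb C[r]$-module
$$\mathbf M=H^*_{T_c}(Y,\Omega;K_S).$$
It is an $\mathbf H$-module, and $j$ acts on it with $j(ax)=j(a)j(x)$. The Gysin sequence embeds $\mathbf M/r\mathbf M$ in $H^*(Y,\Omega;K_S)$. By Proposition 4,
$$j=1\quad\text{on }\mathbf M/r\mathbf M. \tag{8}$$

## 6. Proof of Theorem B

**Lemma 5.** *If $\overline{T_C^*V}$ occurs in $CC(P)$, then $M(P)$ is a subquotient of $\mathbf M/(r-1)\mathbf M$.*

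*Proof.* By localization and (H2),
$$\mathbf M/(r-1)\mathbf M\cong H^*(S\cap V,\Omega\cap V;K_\nu).$$
Positive Ext classes between perverse sheaves raise cohomological degree. So this $H$-module has a filtration with associated graded module
$$\bigoplus_PM(P)\otimes H^*(S\cap V,\Omega\cap V;P).$$
By dilation, the second factor is the local Morse group of $P|_{S\cap V}$ at $e$ for $-\operatorname{Re}F$. Moreover, $S\cap V$ is a normal slice to $C$ in $V$.

The conormal space to $C$ at $e$ is the part of $\mathfrak z(e)$ of $(h+h')$-weight $-2$. The part of $\mathfrak z(e)$ of $h$-weight $l\ge0$ is a module for $(e',h',f')$. On it, $\operatorname{ad}f'$ maps $h'$-weight $-l$ onto $h'$-weight $-l-2$.

Hence $(e,f')$ has a dense $Z_G(\lambda)$-orbit in $T^*_CV$, and so it is a generic conormal vector. The dimension of the Morse group is therefore the multiplicity of $\overline{T_C^*V}$ in $CC(P)$. ∎

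It remains to prove that $\mathbf M/(r-1)\mathbf M$ is unitary. Let $\phi_F$ denote vanishing cycles, normalized to preserve perverse sheaves. We use the description [KS, §8.6]
$$\mathcal V=\phi_FK_S\cong R\Gamma_{\{\operatorname{Re}F\le0\}}(K_S)|_{F=0}.$$

**Lemma 6.** *All stratified critical points of $F$ on $Y$ lie in $e+(\mathfrak z(f)\cap\mathfrak z(f'))$. The weights of $T$ on this space are strictly negative.*

*Proof.* For $x\in S$, consider the map
$$\mathfrak z(f)\oplus[f,\mathfrak g]\to\mathfrak g,\qquad(y,y')\mapsto y+[x,y'].$$
It is bijective for $x=e$. By dilation it is bijective for every $x\in S$.

Suppose $x$ is critical on $Gx\cap S$. Then $f'$ annihilates $[x,\mathfrak g]\cap\mathfrak z(f)$, so $f'\in\mathfrak z(x)+[f,\mathfrak g]$. Hence
$$[x,f']\in[x,[f,\mathfrak g]]\cap\mathfrak z(f)=0.$$
Both $h$ and $h'$ have nonpositive weights on $\mathfrak z(f)\cap\mathfrak z(f')$. So the weights of $T$ there are at most $-2$. ∎

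In particular, all critical points have $F=0$. In the formula for $\mathcal V$ we may therefore restrict to $\{\operatorname{Re}F=0\}$ instead, which shows that $j$ acts on $\mathcal V$. Restriction gives a $j$-equivariant isomorphism $\mathbf M\cong H^*_{T_c}(Y,\mathcal V)$, since by dilation both sides are the equivariant stalk at $e$.

**A polarizable module.** Use the construction of §3. The invariant function $F$ descends to $X$ and $Q$. Put
$$\mathbf B^d=H^d(X,\phi_FK_X).$$
By Lemma 6, $\phi_FK_X$ is supported in $p^{-1}(0)$. Vanishing cycles commute with proper direct image, so $\phi_Fp_*K_X$ is supported at the point $0\in Q$. For such a complex, perverse and ordinary cohomology agree.

Applying the exact functor $\phi_F$ to (4) now gives an isomorphism of graded $\mathbf H$-modules
$$\mathbf B\cong\bigoplus_AB_A\otimes(\phi_FA)_0 .$$
By Proposition 2, $\mathbf B$ is polarizable. Fix pairings as in (HR).

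**Comparison with $\mathbf M$.** By Lemma 6 we also have
$$\mathbf B^d=H_{T_c}^{d+N-1}\big((Y\times\mathbb C^N)\setminus\{(e,0)\},\ \mathcal V\boxtimes\mathbb C\big).$$
Let $j$ act on $\mathbb C^N$ by complex conjugation. Then $j$ acts on $\mathbf B$, compatibly with (7) and with the restriction map from $\mathbf M$.

Since $\mathcal V$ is perverse, the equivariant costalk of $\mathcal V\boxtimes\mathbb C$ at $(e,0)$ lies in degrees at least $2N$. Hence restriction is an isomorphism
$$\mathbf M^{d+N-1}\xrightarrow{\ \sim\ }\mathbf B^d\qquad(d<N). \tag{9}$$

**The signs.** Since $jr=-rj$, the operator $j$ preserves each $\mathrm{Prim}^{-d}\subset\mathbf B$. This space maps isomorphically onto $(\mathbf B/r\mathbf B)^{-d}$, where $j=1$ by (8) and (9). Thus
$$j=(-1)^m\quad\text{on }r^m\mathrm{Prim}^{-d}.$$
By (HR), the form $\{x,y\}=(x,jy)$ on $\mathbf B^0$ is Hermitian and positive definite.

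**Invariance.** Multiplication by $r$ is bijective between high degrees of $\mathbf M$. So for large $N$, (9) identifies $\mathbf B^0$ with the summand of $\mathbf M/(r-1)\mathbf M$ of parity $N-1$. Under this identification $\tilde\xi$ acts as $\tilde\xi r^{-1}$.

The group $W$ commutes with $j$, so it preserves $\{\ ,\ \}$. For $\xi\in\mathfrak t^*_{\mathbb R}$, (7) gives
$$\{\tilde\xi r^{-1}x,y\}=(x,\tilde\xi r^{-1}jy)=-(x,j\tilde\xi r^{-1}y)=-\{x,\tilde\xi r^{-1}y\}.$$
So the form is $*$-invariant. Taking $N$ of each parity shows that $\mathbf M/(r-1)\mathbf M$ is unitary. Together with Lemma 5, this proves Theorem B. ∎

## 7. Proof of Theorem A

### Absolutely simple adjoint groups

Let $G$ be the centralizer of $\psi(W_k)$ in the simply connected dual group. It is connected and reductive [L3, II, 6.20], and it contains both copies of $SL_2$. The space $V$, the group acting on it, and the orbit $C_\psi$ are those of Theorem B. Let $q$ be the order of the residue field.

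We use two published results.

1. Lusztig's correspondence [L3, II, §9 and 10.11] first attaches to $\pi$ a simple module over the affine Hecke algebra of its type. His two reduction theorems are then applied at the compact part of the central character. (Take his subspace $\diamond$ to contain $i\mathbb R$.) If $\pi$ has infinitesimal parameter $\lambda_\psi$, the result is a simple module over a graded Hecke algebra $\mathbf H$ of $G$, with $r=\frac12\log q$. After rescaling $\mathfrak t^*$, this module is $M(P(\pi))$.

2. Both steps preserve and reflect unitarity. For the passage from $\mathbf G(k)$ to the affine Hecke algebra, see [BC1, §1.2], where unipotent representations of simple adjoint groups are case (3). For the passage to the graded algebra with the anti-involution $*$, see [BC1, §2], following [BM].

Theorem B now gives Theorem A for these groups.

The normalizations in the literature differ by dualizing local systems, by the sign of $r$, by the Iwahori–Matsumoto involution, and by twists by characters of finite order. The first preserves characteristic cycles, and the others preserve unitarity. So the conclusion holds for each normalization.

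### General groups

Solleveld's correspondence [So3] is built from the case just treated. It is compatible with products, with unramified restriction of scalars, and with twists by weakly unramified characters. The first two compatibilities give Theorem A for all adjoint groups.

Let $\eta:\mathbf G\to\mathbf G_{\rm ad}$ be the quotient map. By [So4], $\pi({}^L\eta\circ\phi',\rho)$ is a summand of $\eta^*\pi(\phi',\rho')$ whenever the restriction of the enhancement $\rho$ contains $\rho'$.

After conjugation we can write $\psi=z\cdot({}^L\eta\circ\psi')$. Here $\psi'$ is an unramified Arthur parameter of $\mathbf G_{\rm ad}$, and $z$ is a compact central element of the dual group. The element $z$ defines a unitary weakly unramified character $\chi_z$.

The spaces $V$ for $\psi$ and $\psi'$ coincide. The groups acting on them have the same identity component modulo centres. Restricting equivariance decomposes $P(\pi)$ into a sum of sheaves $P(\pi')$, where the $\pi'$ are representations of $\mathbf G_{\rm ad}(k)$. By the results just quoted, $\pi$ is a summand of $\chi_z\otimes\eta^*\pi'$ for each of these $\pi'$.

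Let $\pi\in\Pi_\psi$. By additivity of characteristic cycles, at least one such $\pi'$ lies in $\Pi_{\psi'}$. That representation is unitary, and hence so is $\pi$. ∎

## 8. A signature theorem

Proposition 2 also applies outside Arthur packets. Take any $\nu$ as in (3), and $P=IC(C,\mathcal L)$ with $M(P)\ne0$. Every simple $H$-module with rational central character arises in this way.

Choose $e\in C$ and $S$ as in §3. Let $S^-\subset S$ be the subspace of negative $T$-weights. Consider the graded $\mathbf H$-module
$$\mathbf I=\operatorname{im}\big(H^*_{T}(S,S\setminus S^-;K_S)\to H_T^*(S^-,K_S)\big).$$
The component group of $Z_G(e,h,f,\lambda)$ acts on $\mathbf I$ and commutes with $\mathbf H$. Let $\mathbf I_P$ be the multiplicity space of its representation $\mathcal L_e$.

After setting $r=1$, the map above becomes the costalk-to-stalk map of $K_\nu|_{S\cap V}$ at $e$. On a simple perverse sheaf, the costalk-to-stalk map in cohomology is zero unless the sheaf is supported at the point. Hence
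$$\mathbf I_P/(r-1)\mathbf I_P=M(P).$$
Since $M(P)$ is simple, it comes from degrees of a single parity $\epsilon$. Let $\mathsf F_i\subset M(P)$ be the image of $\mathbf I_P^{2i+\epsilon}$. These subspaces form an increasing $W$-stable filtration.

**Theorem C.** *The module $M(P)$ has a $\bullet$-invariant Hermitian form that is nondegenerate on each $\mathsf F_i$ and definite of sign $(-1)^i$ on $\mathsf F_i\cap\mathsf F_{i-1}^\perp$.*

*Suppose moreover that the longest element $w_0\in W$ acts by $-1$ on $\mathfrak t$. Then $M(P)$ is unitary if and only if $w_0$ acts on every $\mathsf F_i/\mathsf F_{i-1}$ by $(-1)^i$, up to one overall sign.*

*Proof.* Let $A$ be the skyscraper sheaf at $0\in Q$. By the same property of costalk-to-stalk maps,
$$B_A=\operatorname{im}\big(H^*_{p^{-1}(0)}(X,K_X)\to H^*(p^{-1}(0),K_X)\big).$$
As in (9), deleting the origin of $E$ changes these groups only in degrees at least $N-c$, with $c$ independent of $N$. So $B_A^d=\mathbf I^{d+N-1}$ for $d<N-c$.

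Take $N$ large with $N-1\equiv\epsilon\pmod 2$, and let $B$ be the multiplicity space of $\mathcal L_e$ in $B_A$. It is polarizable by Proposition 2, and $B^0=M(P)$. Up to reindexing, the filtration $\mathsf F$ consists of the subspaces
$$r^mB^{-2m}=\bigoplus_{l\ge m}r^l\mathrm{Prim}^{-2l}.$$
The first assertion is now (HR), after changing the overall sign if necessary.

If $w_0=-1$, then $w_0$ commutes with $W$ and anticommutes with each $\tilde\xi$. So $(x,w_0y)$ is the $*$-invariant Hermitian form on $M(P)$, which is unique up to a real scalar. The involution $w_0$ preserves each $\mathsf F_i\cap\mathsf F_{i-1}^\perp$. The form is therefore definite exactly under the stated condition. ∎

## References

[AIMV] J. Adams, A. Ionov, L. Mason-Brown, D. Vogan, *The unitarity of Arthur packets for real reductive groups*, arXiv:2606.01609.

[AO] J. Antor, E. Okada, *A microlocal description of Aubert–Zelevinsky duality on unipotent L-parameters*, arXiv:2605.06180.

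[A1] J. Arthur, *Unipotent automorphic representations: conjectures*, Astérisque 171–172 (1989).

[A2] J. Arthur, *The endoscopic classification of representations*, AMS, 2013.

[BC1] D. Barbasch, D. Ciubotaru, *Unitary equivalences for reductive p-adic groups*, Amer. J. Math. 135 (2013).

[BC2] D. Barbasch, D. Ciubotaru, *Hermitian forms for affine Hecke algebras*, arXiv:1312.3316.

[BM] D. Barbasch, A. Moy, *A unitarity criterion for p-adic groups*, Invent. Math. 98 (1989); *Reduction to real infinitesimal character in affine Hecke algebras*, J. Amer. Math. Soc. 6 (1993).

[BL] J. Bernstein, V. Lunts, *Equivariant sheaves and functors*, Lecture Notes in Math. 1578.

[Ci] D. Ciubotaru, *Jantzen filtrations for graded affine Hecke algebras*, arXiv:2609.03651.

[CO] D. Ciubotaru, E. Okada, *Microlocal Arthur packets as a quasi-canonical basis of stable distributions*, arXiv:2610.16931.

[CFMMX] C. Cunningham, A. Fiori, A. Moussaoui, J. Mracek, B. Xu, *Arthur packets for p-adic groups by way of microlocal vanishing cycles of perverse sheaves, with examples*, Mem. Amer. Math. Soc. 276 (2022).

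[CFZ] C. Cunningham, A. Fiori, Q. Zhang, *Toward the endoscopic classification of unipotent representations of p-adic $G_2$*, preprint, 2021.

[C+] C. Cunningham, A. Hazeltine, B. Liu, C.-H. Lo, M. Ray, B. Xu, J. Schürmann, *Geometrization of Kottwitz–Shelstad transfer and Vogan's conjecture on local Arthur packets*, arXiv:2611.03342.

[CR] C. Cunningham, M. Ray, *Proof of Vogan's conjecture on Arthur packets for $GL_n$ over p-adic fields*, preprint, 2023.

[DV] D. Davis, K. Vilonen, *Unitary representations of real groups and localization theory for Hodge modules*, preprint, 2023.

[Do] S. Donaldson, *Nahm's equations and the classification of monopoles*, Comm. Math. Phys. 96 (1984).

[KS] M. Kashiwara, P. Schapira, *Sheaves on manifolds*, Springer, 1990.

[KL] D. Kazhdan, G. Lusztig, *Proof of the Deligne–Langlands conjecture for Hecke algebras*, Invent. Math. 87 (1987).

[Kr] P. Kronheimer, *Instantons and the geometry of the nilpotent variety*, J. Differential Geom. 32 (1990).

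[L1] G. Lusztig, *Intersection cohomology complexes on a reductive group*, Invent. Math. 75 (1984).

[L2] G. Lusztig, *Cuspidal local systems and graded Hecke algebras*, I: Publ. Math. IHÉS 67 (1988); II: CMS Conf. Proc. 16 (1995); III: Represent. Theory 6 (2002).

[L3] G. Lusztig, *Classification of unipotent representations of simple p-adic groups*, I: IMRN (1995); II: Represent. Theory 6 (2002).

[Sa] M. Saito, *Modules de Hodge polarisables*, Publ. RIMS 24 (1988).

[SV] W. Schmid, K. Vilonen, *Hodge theory and unitary representations of reductive Lie groups*, in Frontiers of Mathematical Sciences, 2011.

[So1] M. Solleveld, *Graded Hecke algebras and equivariant constructible sheaves on the nilpotent cone*, arXiv:2205.07490.

[So2] M. Solleveld, *Graded Hecke algebras, constructible sheaves and the p-adic Kazhdan–Lusztig conjecture*, arXiv:2106.03196.

[So3] M. Solleveld, *A local Langlands correspondence for unipotent representations*, arXiv:1806.11357.

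[So4] M. Solleveld, *Langlands parameters, functoriality and Hecke algebras*, arXiv:1810.12693.

[Vo] D. Vogan, *The local Langlands conjecture*, Contemp. Math. 145 (1993).

[Wi] G. Williamson, *Local Hodge theory of Soergel bimodules*, Acta Math. 217 (2016).
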